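\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Prob}{\mathbf P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\epsilon}

\title{Real-analytic Bernoulli flows and limit theorems on arbitrary closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed connected manifold of dimension at least three carries a real-analytic volume preserving Bernoulli flow, and also a real-analytic volume preserving ergodic diffeomorphism of zero entropy. The Bernoulli flow mixes faster than any polynomial and its time-one map satisfies the Central Limit Theorem. The tool is an analytic surgery by integrable saddles, which changes the manifold but changes the flow, almost everywhere, only by a time change.
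\end{abstract}

\section{Introduction and summary of the main results}

This paper concerns the realisation of ergodic properties on a prescribed manifold, in the real-analytic category. Let $M$ be a closed connected analytic manifold of dimension $n\ge3$ with an analytic volume. We show that $M$ carries an analytic volume preserving flow which is Bernoulli, non-uniformly hyperbolic and rapidly mixing, and whose time-one map satisfies the Central Limit Theorem (Theorem~\ref{thm-B}). We also show that $M$ carries an analytic diffeomorphism of zero topological entropy whose only ergodic measures are the volume and finitely many Dirac masses (Theorem~\ref{thm-C}). Both results come from a transfer principle, Theorem~\ref{thm-A}: up to a null set and a time change, a non-singular analytic volume preserving flow on any closed connected orientable $n$-manifold can be moved to $M$.

In the $C^\infty$ category it is classical that topology does not restrict ergodicity. Ergodic diffeomorphisms and flows on arbitrary manifolds were constructed in \cite{AK70,A74}, Bernoulli diffeomorphisms in \cite{Ka79,BFK81}, and non-uniformly hyperbolic Bernoulli systems in \cite{DP02,HPT04}. These constructions make the dynamics infinitely flat along a singular set, which is impossible for analytic systems. Analytic examples are known on special manifolds: for instance on homogeneous spaces, on surfaces \cite{Ge85,Be24} and on odd-dimensional spheres \cite{FK14}. Fayad and Katok \cite{FK14} call the general question the problem of phase space dependence. To our knowledge it was open whether every closed manifold of dimension $n\ge3$ carries even one ergodic analytic volume preserving diffeomorphism or flow.

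As for statistical properties, \cite{PSS20} gives $C^{1+\beta}$ examples on surfaces with polynomial mixing and the CLT, and \cite[Problem 5.8]{DDKN22} asks for a $C^\infty$ example with the CLT on every manifold. For $n\ge3$, Theorem~\ref{thm-B} gives an analytic one.

Our starting point is the treatment of almost Anosov flows by Bruin, Terhesiu and Todd \cite{BTT21}. They alter an Anosov flow locally by a saddle with an explicit first integral, a product of powers. The first integral gives the passage times, and so the tail of the roof function, and twisted transfer operators then give limit theorems. We use this scheme with saddles that change the topology of the manifold. Our local models have a complete set of first integrals, which identifies the model, off a compact invariant set, with a flow box from which a slit has been removed. This identification is an analytic map between open sets. It can therefore serve as a transition map in an analytic atlas, and no cut-off function enters the construction.

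Several other ideas are borrowed. Volume preserving surgery on flows appears in \cite{Ku96}. The closest construction we know is that of Jiang and Zhang \cite{JZ26}, who obtain a $C^\infty$ exponentially mixing flow on $\T^3$ from a suspension flow, by a surgery along periodic orbits that creates equilibria. The manifolds underlying our models are the quadrics of Morse theory and families of circle quotients as in \cite{GS89}. Lemma~\ref{lem-gen} is a version, with a smaller structure group, of results in \cite{Fu20}. The use of a Diophantine ratio for rapid mixing is due to Dolgopyat \cite{D98}, and truncation of the roof function follows Melbourne \cite{Me18}.

We do not claim exponential mixing. Also, being the time-one map of a flow, our Bernoulli diffeomorphism has one zero Lyapunov exponent.

\paragraph{Organisation of the paper:}
Section~\ref{sec-setup} describes the local models as ODEs, inserts them into a given flow, estimates the tail of the time change, and states the main results. Section~\ref{sec-cob} shows that every manifold can be reached. Section~\ref{sec-abs} lists abstract hypotheses on a suspension flow, under which Section~\ref{sec-mix} proves rapid mixing and the CLT. The hypotheses are checked in Appendix~\ref{sec-ver}.

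\paragraph{Notation:}
We write $a\ll b$ or $a=O(b)$ if $|a|\le Cb$. The positive constants $c,C$ may change from line to line, and $O(t^{-\infty})$ means $O(t^{-j})$ for every $j$. Analytic means real-analytic. A \emph{volume} is a positive analytic density, so manifolds need not be orientable.

\section{The setup for saddle modifications}\label{sec-setup}

By the embedding theorem of Morrey and Grauert \cite{Mo58,Gr58}, analytic manifolds carry analytic metrics and volumes, and smooth maps between them can be $C^k$ approximated on compact sets by analytic maps. Hence diffeomorphic closed analytic manifolds are analytically diffeomorphic. Approximating a classifying map, we may take any bundle with compact structure group over a closed manifold to be analytic, with an analytic connection.

The \emph{flux} of a vector field $X$ with respect to a volume $\mu$ is the tensor $X\otimes\mu$. It is unchanged by the time change $(X,\mu)\mapsto(X/g,g\mu)$, and whether $X$ preserves $\mu$ depends only on the flux. The flux induces a density on every hypersurface transverse to $X$.

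\subsection{Description via ODEs}

A local model is built from Euclidean vector bundles $\xi_0,\dots,\xi_q$, of real ranks $d_0,\dots,d_q\ge1$, over a closed connected analytic manifold $B$, a group $G$, and polynomials $e_0=0,e_1,\dots,e_q$. There are two types.

\begin{itemize}
\item \emph{Type 1.} Here $q=1$, $B$ is a point, $G$ is trivial and $e_1(z)=z^2-4$.
\item \emph{Type 2.} Here $q=2$ and $\K=\R$ or $\C$. The bundle $\xi_0\oplus\xi_1\oplus\xi_2$ has fibre $\K^3$, and its structure group is generated by complex conjugation and the diagonal matrices with entries of modulus one. The group $G$ of scalars of modulus one acts on each fibre. We take $e_1(z)=z^2+z-2$ and $e_2(z)=z^2-z-2$.
\end{itemize}
Set
\[
W=\{(u_0,\dots,u_q,z)\in(\xi_0\oplus\dots\oplus\xi_q)\times\R:\ |u_i|^2=|u_0|^2+e_i(z)\text{ for all }i\}/G .
\]
Write $p\in B$ for the base point, $\ell_i=|u_i|^2$ and $y=\ell_0$. At most two of the $\ell_i$ vanish at any point. Two vanish exactly over the \emph{corners} $(z,y)=(\pm2,0)$ and, for type 2, $(0,2)$. At a corner with $\ell_i=\ell_j=0$ we have $e_i'\ne e_j'$. So the defining equations are independent, $G$ acts freely, and $W$ is an analytic manifold. Let
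\[
K=\{\ell_1\cdots\ell_q=0\}=\{\ell_0\cdots\ell_q=0,\ |z|\le2\}.
\]

With $S\xi$ denoting the unit sphere bundle, and products taken over $B$, put
\[
N=(S\xi_1\times\dots\times S\xi_q)/G,\qquad
\nu=(\xi_0\times S\xi_1\times\dots\times S\xi_q)/G .
\]
Then $\nu$ is a vector bundle of rank $d_0$ with zero section $N$, so $\dim N\le\dim W-2$. Let $\cS$ be its unit sphere bundle. Fix an analytic metric on $B$, and let $df$ be the volume on $\cS$ given by this metric and the round measures on the spheres.

Let $a_i=d_i/2$. Where all $\ell_i>0$ we use polar coordinates $(z,y,f)$ on $W$, with $f=[u_0/|u_0|,\dots,u_q/|u_q|]\in\cS$. The density
\[
\mu_W=\prod_{i=0}^q\ell_i^{a_i-1}\,dz\,dy\,df
\]
extends to a volume on $W$. Indeed, up to a constant it is the Euclidean density divided by the differentials of the defining equations, pushed down to the quotient by $G$. Likewise $\mu_\nu=d(|u_0|^{d_0})\,df$ is a volume on $\nu$.

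For type 2, fix an analytic connection. Let $Y$ be the gradient of an analytic Morse function on $B$, scaled so that $\gamma=\operatorname{div}Y$ satisfies $|\gamma|\le\frac14$. Put $\tilde a_0=a_0$, $\tilde a_1=a_1-\gamma(p)$ and $\tilde a_2=a_2+\gamma(p)$. For type 1, put $Y=0$, $\gamma=0$ and $\tilde a_i=a_i$. In both cases $\tilde a_i\ge\frac14$. The analytic vector field $X_W$ is given by
\begin{equation}\label{eq-ode}
\dot z=\sum_i\tilde a_i\prod_{j\ne i}\ell_j,\qquad
\dot u_i=\tfrac12\lambda_iu_i,\qquad
\dot p=-(\lambda_1-\lambda_2)Y(p),
\end{equation}
where $\dot u_i$ is the covariant derivative, the last equation is omitted for type 1, and
\[
\lambda_i=\sum_{j\ne i}\tilde a_j\,(e_i'-e_j')\prod_{k\ne i,j}\ell_k .
\]
Since $\dot\ell_i-\dot\ell_0=\lambda_i\ell_i-\lambda_0\ell_0=e_i'\dot z$, this field is tangent to $W$. For type 1 it is simply the quadratic field
\[
\dot u_0=-a_1zu_0,\qquad\dot u_1=a_0zu_1,\qquad\dot z=a_1|u_0|^2+a_0|u_1|^2
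\]
on a quadric. For type 2, the drift $Y$ serves only to make the zeros isolated.

We next write down the first integrals. Let $Y_r$ denote the flow of $Y$, and also its lift to $\nu$ by parallel transport. On $W\setminus K$, let $\psi=\log(\ell_1/\ell_2)$ for type 2 and $\psi=0$ for type 1. Define
\[
J=\exp\int_0^\psi\gamma(Y_rp)\,dr,\qquad
I=J^{-1}\prod_{i=0}^q\ell_i^{a_i},\qquad
\varrho=\Big(J^{-1}\prod_{i=1}^q\ell_i^{a_i}\Big)^{1/d_0},
\]
\[
\Lambda(u_0,\dots,u_q,z)=\Big(Y_\psi\Big[\varrho u_0,\frac{u_1}{|u_1|},\dots,\frac{u_q}{|u_q|}\Big],\ z\Big)\in\nu\times\R .
\]
Because $|\log J|\le|\psi|/4$, at each point $I$ is a product of powers of the $\ell_i$ with exponents in $[\frac14,a_i+\frac14]$. So $I$ extends continuously by zero to $K$, the map $(I,z):W\to\R^2$ is proper, and
\begin{equation}\label{eq-I4}
\min_i\ell_i\gg I^4\quad\text{on compact sets.}
\end{equation}
On $\nu$ we write $I=|u_0|^{d_0}$, so that $\Lambda$ preserves both $I$ and $z$.

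\begin{prop}\label{prop-chart}
The map $\Lambda$ is an analytic diffeomorphism from $W\setminus K$ onto $(\nu\times\R)\setminus(N\times[-2,2])$. It carries $X_W\otimes\mu_W$ to the flux $\partial_z\otimes(dz\,\mu_\nu)$. In particular, $X_W$ preserves $\mu_W$.
\end{prop}

\begin{proof}
The map is clearly analytic. In polar coordinates it is $(z,y,f)\mapsto(z,I,\bar f)$, where $\bar f=Y_\psi f$. Let $\bar p=Y_\psi p$, so that $\log J=\int_{-\psi}^0\gamma(Y_r\bar p)\,dr$.

For type 2 we have $\dot\psi=\lambda_1-\lambda_2$. So $f$ moves along the lift of $-\dot\psi\,Y$, and $\bar f$ is constant on orbits; for type 1 this is clear. Hence $\frac{d}{dt}\log J=\gamma(p)\dot\psi$. By antisymmetry $\sum\tilde a_i\lambda_i=0$, that is, $\sum a_i\lambda_i=\gamma(p)\dot\psi$. Thus $I$ is constant on orbits too, and $\Lambda_*X_W=\dot z\,\partial_z$.

The map $(z,y,f)\mapsto(z,y,\bar f)$ is a bijection with Jacobian $J$. For fixed $z$ and $\bar f$,
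\[
\partial_y\log I=\sum_i\tilde a_i/\ell_i>0 ,
\]
and $I$ runs from $0$ to $\infty$ as $y$ runs over the half-line on which all $\ell_i>0$. So $\Lambda$ is a bijection between the two sets $\{I>0\}$. It is also a bijection between the two sets $\{I=0,\ |z|>2\}$, where for each $z$ it is given by a map $Y_\psi:N\to N$. Multiplying the two Jacobians gives
\[
\Lambda^*(dz\,\mu_\nu)=JI\sum_i\frac{\tilde a_i}{\ell_i}\,dz\,dy\,df=\dot z\,\mu_W .
\]
By continuity these identities hold on all of $W\setminus K$. There $\dot z>0$, so $\Lambda$ is a diffeomorphism and preserves the flux.
\end{proof}

As in \cite{BTT21}, the first integral controls the passage time. For $0<\delta\le1$ let $W_\delta=\{I<\delta,\ |z|<3\}$, a relatively compact neighbourhood of $K$.

\begin{prop}\label{prop-pass}
(a) The field $X_W$ has finitely many zeros. They are hyperbolic and lie in $K$. Every point of $W_\delta\cap\{I=0\}$ tends to a zero, within $W_\delta$, in forward or in backward time.

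(b) An orbit with $0<I<\delta$ crosses $W_\delta$ from $z=-3$ to $z=3$ in time $O(1+|\log I|)$. The time it spends in $W_\delta$ outside a given neighbourhood of the zeros is bounded, uniformly in the orbit.
\end{prop}

\begin{proof}
We have $\dot z\ge0$, with equality exactly over the corners. Over a corner with $\ell_i=\ell_j=0$, the numbers $\lambda_i,\lambda_j$ are non-zero and of opposite signs. For type 2 the remaining $\lambda_k$ vanishes there, so $\lambda_1-\lambda_2\ne0$ over all three corners. Using $(u_i,u_j,p)$ as local coordinates in \eqref{eq-ode}, we see that the zeros are the points over the corners with $Y(p)=0$, and that they are hyperbolic.

The sets $K$ and $\{I=0\}$ are invariant. So a point of $W_\delta\cap\{I=0\}$ stays in a compact subset of $W_\delta$ in forward time if $z\le2$, and in backward time otherwise. Since $z$ is monotone, $(z,y)$ tends to a corner. Then $p$ eventually moves monotonically along a gradient line, with $|\lambda_1-\lambda_2|\ge c$, and tends to a critical point. This proves (a).

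Since $z$ is monotone, the time spent outside any fixed neighbourhood of the fibres over the corners is bounded. Choose such neighbourhoods $V\Subset V'$ so that, on each component of $V'$, some $\lambda_i\ge c$ and (for type 2) $|\lambda_1-\lambda_2|\ge c$. Passing between $V$ and the complement of $V'$ takes a definite time outside $V$. Hence only boundedly many maximal stays in $V'$ meet $V$. During each of them some $\ell_i$ grows exponentially, so by \eqref{eq-I4} it lasts $O(1+|\log I|)$. During each stay the Morse function is monotone, and changes at a definite rate unless $p$ is near a critical point. This proves (b).
\end{proof}

\subsection{Description via time changes, tail estimates}

Fix a closed connected orientable analytic manifold $M_0$ of dimension $n\ge3$, a volume $\mu_0$, and an analytic vector field $X_0$ without zeros whose flow $\varphi^0_t$ preserves $\mu_0$.

\begin{defn}\label{def-mod}
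Let $X$ be an analytic vector field preserving a volume $\mu$ on a closed connected analytic $n$-manifold $M$. We call $X$ a \emph{saddle modification} of $X_0$ if there are an open set $\Omega\subset M_0$, an analytic embedding $\Phi:\Omega\to M$ and an analytic function $\rho$ on $\Omega$, with $\inf\rho>0$, such that the following hold.
\begin{itemize}
\item[{\bf(M1)}] $\Phi^*X=X_0/\rho$ and $\Phi^*\mu=\rho\mu_0$, and $\Phi(\Omega)$ has full measure.
\item[{\bf(M2)}] Almost every $X_0$-orbit lies in $\Omega$, and $\Omega$ meets every open orbit segment of time length $\frac1{10}$.
\item[{\bf(M3)}] The zeros of $X$ are hyperbolic and finite in number. An $X$-orbit that tends to a zero neither in forward nor in backward time is the image of an $X_0$-orbit lying in $\Omega$.
\item[{\bf(M4)}] For each neighbourhood $U$ of the zeros, the $X$-time that the segment $\Phi(\varphi^0_{[0,1]}x)$ spends outside $U$ is essentially bounded in $x$.
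\item[{\bf(M5)}] The total $X$-time $T(x)=\int_0^1\rho(\varphi^0_tx)\,dt$ of this segment satisfies $\mu_0(T>t)\ll e^{-ct}$.
\end{itemize}
\end{defn}

The field $X_0$ is a saddle modification of itself. The notion is invariant under analytic diffeomorphisms, and under the time changes $(X,\mu)\mapsto(X/g,g\mu)$ with $g>0$ analytic on $M$. Call a manifold \emph{good} if it carries a saddle modification of $X_0$. This depends only on its diffeomorphism type, and a good manifold carries a saddle modification for every volume.

Given a local model $W$ of dimension $n$ and a smooth open embedding $\iota_0:\nu\times\R\to M$, define the \emph{insertion} of $W$ along $\iota_0$ by
\[
M(\iota_0)=\big(M\setminus\iota_0(N\times[-2,2])\big)\cup_{\iota_0\circ\Lambda}W .
\]
Both $K$ and $N\times[-2,2]$ are given by $\{I=0,\ |z|\le2\}$, and $(I,z)$ is proper on both $W$ and $\nu\times\R$. Hence $M(\iota_0)$ is Hausdorff and compact. It is connected because $N$ has codimension at least two. Its diffeomorphism type depends only on the germ of $\iota_0$ along $N\times[-2,2]$, up to ambient isotopy.

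\begin{prop}\label{prop-ins}
If $M$ is good, then so is $M(\iota_0)$.
\end{prop}

The proof uses the following form \cite[Theorem 4.4.1]{EM02} of Gromov's directed embedding theorem; see also \cite{RS01}. Let $V\subset M$ be a hypersurface and $N\subset V$ a closed submanifold of positive codimension. Let $H_s(x)\subset T_xM$, $x\in V$, $s\in[0,1]$, be a homotopy of hyperplanes with $H_0=TV$. Then there are an isotopy of $V$ taking $N$ to some $\tilde N$, and an isotopy of embeddings into $M$ of a neighbourhood of $\tilde N$ in $V$, starting at the inclusion, whose tangent planes are as close as we wish to $H_s$ in the Grassmann bundle.

\begin{proof}[Proof of Proposition~\ref{prop-ins}]
Let $X$ be a saddle modification on $M$, with flow $\varphi_t$.

{\bf An analytic flow box:}
By general position we may assume that $X\ne0$ on $V=\iota_0(D\times\{0\})$, where $D\subset\nu$ is a small disc bundle. Since $V$ retracts onto $N$ and $\dim N\le n-2$, any two sections of an $S^{n-1}$-bundle over $V$ are homotopic. In particular, the unit normal of $V$ on the side $z>0$ is homotopic to $X/|X|$. Apply the quoted theorem to the orthogonal hyperplanes. After shrinking $D$, we find that $\iota_0|_{D\times\{0\}}$ is isotopic to an embedding $j$ transverse to $X$, with $X$ pointing to the positive side. These properties are $C^1$ open, so we may take $j$ analytic.

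The flux through $j(D)$ is $\alpha\mu_\nu$ with $\alpha>0$ analytic. Near $N$, the equation
\[
\int_0^{\beta(x)}r^{d_0-1}\alpha(rx)\,dr=1/d_0
\]
defines an analytic function $\beta>0$. The map $x\mapsto\beta(x)x$ is an embedding near $N$, is isotopic to the inclusion, and pulls $\alpha\mu_\nu$ back to $\mu_\nu$. So we may assume that $\alpha=1$ near the closure of $D=\{I<\delta\}$. For small $\eps>0$,
\[
\iota(x,z)=\varphi_{\eps z}(j(x))
\]
is an analytic embedding of a neighbourhood of $\overline D\times[-3,3]$, and it carries $\partial_z\otimes(dz\,\mu_\nu)$ to $X\otimes\mu$. By isotopy extension and uniqueness of collars, $\iota$ is ambient isotopic to $\iota_0$ near $N\times[-2,2]$.

Since $j(N)$ meets each orbit in a discrete set of times, the open set $\Omega\setminus\Phi^{-1}(j(N))$ meets every open $X_0$-orbit segment of length $\frac1{10}$. By compactness of $M_0$, so does some compact subset $Q$ of it. We take $\eps$ so small that $\iota(N\times[-2,2])$ misses $\Phi(Q)$ and $6\eps<\inf\rho$.

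{\bf Gluing:}
Let
\[
M'=\big(M\setminus\iota(N\times[-2,2])\big)\cup_{\iota\circ\Lambda}W_\delta .
\]
The gluing map is an analytic diffeomorphism between open sets. So $M'$ is an analytic manifold, and it is diffeomorphic to $M(\iota_0)$. By Proposition~\ref{prop-chart}, the fluxes $X\otimes\mu$ and $X_W\otimes\mu_W$ define a single analytic flux on $M'$. Choose any volume $\mu'$ on $M'$ and write this flux as $X'\otimes\mu'$. Outside the box $\mathcal B=\iota(D\times(-3,3))$ the field $X'$ is a time change of $X$, and on $W_\delta$ it is a time change of $X_W$. Both factors are bounded above and below.

Let $\Omega'=\Omega\setminus\Phi^{-1}(\iota(N\times[-2,2]))$, and regard $\Phi|_{\Omega'}$ as a map to $M'$. It preserves the flux and $K$ is null, so (M1) holds for some $\rho'$. We have $\inf\rho'>0$ because $\dot z$ is bounded on $W_\delta$. The $X$-orbits that meet $j(N)$ form a null set and $Q\subset\Omega'$, which gives (M2). By Proposition~\ref{prop-pass}, an $X'$-orbit either tends to a new zero in one time direction, or is a reparametrised complete $X$-orbit missing $j(N)$. This gives (M3).

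{\bf The tail estimate:}
Each passage of an $X$-orbit through $\mathcal B$ takes time $6\eps$. So a passage that meets $\Phi(\varphi^0_{[0,1]}x)$ is contained in $\Phi(\varphi^0_{[-1,2]}x)$. As $\overline{\mathcal B}$ contains no zero, (M4) for $X$ bounds the number of such passages. Now Proposition~\ref{prop-pass}(b) gives (M4) for $X'$. It also gives
\[
T'(x)\ll T(x)+1+|\log I_*(x)| ,
\]
where $I_*(x)$ is the least value of $I$ among these passages, and $I_*(x)=1$ if there is none. For $\eta\le\delta$ let $\mathcal B_\eta=\mathcal B\cap\{I<\eta\}$. By (M1) and the invariance of $\mu_0$,
\[
6\eps\,\mu_0(I_*<\eta)\le\int_{M_0}\int_{-1}^2\big(\rho\,1_{\Phi^{-1}\mathcal B_\eta}\big)\circ\varphi^0_t\,dt\,d\mu_0=3\mu(\mathcal B_\eta)\ll\eta .
\]
So $|\log I_*|$ has an exponential tail, and (M5) holds for $X'$.
\end{proof}

\subsection{Main results}

In this subsection $M$ is any closed connected analytic manifold of dimension $n\ge3$, and $\mu$ is any volume on $M$ of total mass one.

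\begin{thm}\label{thm-A}
Let $X_0$ be an analytic volume preserving vector field without zeros on a closed connected orientable $n$-manifold. Then $M$ carries a saddle modification of $X_0$ that preserves $\mu$.
\end{thm}

Theorem~\ref{thm-A} is proved in Section~\ref{sec-cob}. We apply it to two choices of $X_0$.

\begin{thm}\label{thm-B}
There is an analytic flow $\varphi_t$ on $M$ that preserves $\mu$ and has the following properties.
\begin{itemize}
\item[(a)] It is Bernoulli, and its Lyapunov exponents are non-zero except in the flow direction. In particular, $\varphi_1$ is an analytic Bernoulli diffeomorphism.
\item[(b)] It is rapidly mixing of all orders. That is, let $F=\prod_iv_i\circ\varphi_{-s_i}$ and $G=\prod_jw_j\circ\varphi_{t_j}$ be finite products, with $v_i,w_j\in C^\infty(M)$. Then, as $t\to\infty$, uniformly in $s_i,t_j\ge0$,
\[
\int F\cdot G\circ\varphi_t\,d\mu=\int F\,d\mu\int G\,d\mu+O(t^{-\infty}).
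\]
\item[(c)] For every $v\in C^\infty(M)$ of zero mean, $k^{-1/2}\sum_{j<k}v\circ\varphi_j$ converges in distribution to $\mathcal N(0,\sigma^2(v))$ as $k\to\infty$. Moreover, $\sigma^2(v)>0$ for some $v$.
\end{itemize}
\end{thm}

\begin{proof}
Appendix~\ref{sec-ver} applies Theorem~\ref{thm-A} to the suspension of a hyperbolic toral automorphism and obtains an analytic flow satisfying (H1)--(H4) of Section~\ref{sec-abs}. It also proves the statements on the exponents and on the variance. Proposition~\ref{prop-mix} then gives (b) and (c). Finally, a weakly mixing $C^2$ flow that preserves a smooth probability measure, and has non-zero exponents except in the flow direction, is Bernoulli; see \cite[\S9]{Pe77} and \cite{OW98}.
\end{proof}

\begin{thm}\label{thm-C}
There is an analytic diffeomorphism of $M$, of zero topological entropy, whose ergodic invariant probability measures are $\mu$ and the Dirac masses at finitely many hyperbolic fixed points.
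\end{thm}

\begin{proof}
Apply Theorem~\ref{thm-A} to a minimal linear flow on $\T^n$, and let $\varphi_t$ be the resulting flow. Let $m$ be an invariant probability measure giving no mass to the zeros. By (M3) and Poincar\'e recurrence, $m$ is carried by images of $X_0$-orbits lying in $\Omega$. So $\rho^{-1}\Phi^*m$ is a finite $X_0$-invariant measure, hence a multiple of $\mu_0$, and $m=\mu$. In particular $\mu$ is ergodic. With respect to $\mu$, the flow is a suspension of a toral translation under an integrable roof function, so it has zero entropy by Abramov's formula.

Choose $t>0$ such that $\varphi_t$ is ergodic for $\mu$; only countably many $t$ are excluded. Let $m$ be a $\varphi_t$-invariant probability measure giving no mass to the zeros. Then $t^{-1}\int_0^t(\varphi_s)_*m\,ds$ is flow-invariant, so it equals $\mu$. Since $\mu$ is extremal for $\varphi_t$, we get $m=\mu$. The variational principle now shows that $\varphi_t$ has zero topological entropy.
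\end{proof}

\section{Surgery and cobordism}\label{sec-cob}

We write $[M]$ for the unoriented or the oriented cobordism class, according to context. We use the following standard fact. If $M'$ is obtained from $M$ by replacing a compact codimension zero submanifold $U$ by a manifold $U'$ with the same boundary, then
\begin{equation}\label{eq-cut}
[M']=[M]+[U'\cup_\partial(-U)] .
\end{equation}

\subsection{The effect of an insertion}

\begin{lemma}\label{lem-effect}
(a) For type 1, $M(\iota_0)$ is the result of surgery on the framed sphere $\iota_0:S^{d_1-1}\times\R^{d_0+1}\to M$.

(b) For type 2, let $E=\PP(\xi_0\oplus\xi_1\oplus\xi_2)$ be the associated $\K\PP^2$-bundle. Then $[M(\iota_0)]=[M]+[E]$ in unoriented cobordism. If $\K=\C$ and $M$ and $E$ are oriented, then $M(\iota_0)$ is oriented and $[M(\iota_0)]=[M]\pm[E]$. Composing $\iota_0$ with $z\mapsto-z$ reverses the sign.

(c) In the situation of (b), $\nu\times\R$ embeds in $E$ as an open subset that is not dense.
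\end{lemma}

\begin{proof}
Let $U'\subset W$ and $U\subset\nu\times\R$ be the sets $\{|u_0|^2+z^2\le9\}$. Their interiors contain $K$ and $N\times[-2,2]$ respectively. First scale $Y$ down to zero, and then replace $\varrho$ by $\varrho^s$, with $s$ going from $1$ to $0$. This is an isotopy of embeddings of $W\setminus K$, since the radial coordinate remains increasing in $y$. It joins $\Lambda$ to the map that only normalises $u_1,\dots,u_q$, and the latter identifies $\partial U'$ with $\partial U$. By isotopy extension, $M(\iota_0)$ is obtained from $M$ by replacing $\iota_0(U)$ by $U'$ through this identification.

For type 1 we have $U=S^{d_1-1}\times D^{d_0+1}$. Recording $u_1$ and the direction of $(u_0,z)$ identifies $U'$ with $D^{d_1}\times S^{d_0}$. This proves (a).

For type 2, glue the images of $U'$ and $U$ in the $(z,y)$-plane along their common parabolic arc. The result is a disc with three corners, that is, a triangle $\Theta$. Its $i$th side is the set over which $u_i=0$. Thus
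\[
U'\cup_\partial U\cong\{(\vartheta,u_0,u_1,u_2):\ \vartheta\in\Theta,\ |u_i|^2=k_i(\vartheta)\}/G ,
\]
where $k_i\ge0$ is a defining function of the $i$th side. Two defining functions have a smooth positive ratio, so rescaling the $u_i$ shows that the choice of the $k_i$ does not matter. Barycentric coordinates give $\{\sum|u_i|^2=1\}/G=E$. This proves (c), and (b) follows from \eqref{eq-cut}. For the orientations, note that $U$ is connected when $\K=\C$, so either orientation of $U$ extends to $E$.
\end{proof}

\subsection{Generators of the cobordism groups}

A \emph{split $\PP^r$-bundle} is a bundle $\PP(\xi_0\oplus\dots\oplus\xi_r)$ over a closed manifold, with fibre $\K\PP^r$, whose structure group is generated by conjugation and the diagonal matrices with entries of modulus one. This class is closed under products with closed manifolds and under restriction to closed submanifolds of the base.

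\begin{lemma}\label{lem-gen}
In positive dimensions, the unoriented cobordism groups are generated by split $\PP^2$-bundles. The oriented cobordism groups are generated by orientable split $\PP^2$-bundles with $\K=\C$.
\end{lemma}

\begin{proof}
We first obtain split $\PP^r$-bundles with arbitrary $r\ge1$, using three known results.

(i) The unoriented cobordism ring is generated by the spaces $\R\PP^{2k}$ and the Dold manifolds $P(m,k)=(S^m\times\C\PP^k)/\big((x,w)\sim(-x,\bar w)\big)$ with $k\ge2$ \cite{Do56}. These are split bundles.

(ii) Complex cobordism maps onto oriented cobordism modulo torsion \cite[Ch.~IX]{St68}. The complex cobordism ring is generated by $\C\PP^1$ and the manifolds $B_{ij}$, $j\ge2$, of \cite{BR98}. Each $B_{ij}$ is the projectivisation of a sum of $j$ complex line bundles.

(iii) By \cite{W60}, the torsion of oriented cobordism is generated by regular fibres of maps $V\to S^1$ representing $w_1(V)$. Here $V$ is a product of manifolds $\C\PP^k$, $P(m,k)$ and $Q(m,k)$, with $m$ odd and $k\ge2$ even, and $Q(m,k)$ is the mapping torus of the map of $P(m,k)$ induced by a reflection of $S^m$. Such a $V$ is a split bundle with $\K=\C$. Its fibre is simply connected, so up to homotopy the map to $S^1$ factors through the base. The regular fibres are then split bundles too.

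It remains to reduce to $r=2$. A split $\PP^1$-bundle is a linear sphere bundle, so it bounds. If $\K=\C$ and it is orientable, then so is the disc bundle that it bounds.

Let $E=\PP(\xi_0\oplus\xi_1\oplus\xi)$, where $\xi=\xi_2\oplus\dots\oplus\xi_r$ and $r\ge3$. The submanifold $Z=\PP(\xi_0\oplus\xi_1)$ has normal bundle $\nu_Z=\operatorname{Hom}_\K(\zeta,\xi)$, where $\zeta$ is the tautological line bundle of $Z$. The fibrewise blow-up $\tilde E$ of $E$ along $Z$ is the split $\PP^2$-bundle $\PP(\xi_0\oplus\xi_1\oplus\zeta')$ over $\PP(\xi)$, where $\zeta'$ is the tautological line bundle of $\PP(\xi)$. Blowing up replaces the disc bundle of $\nu_Z$ by its complement in $\PP(\nu_Z\oplus\K)$. So by \eqref{eq-cut},
\[
[E]=[\tilde E]\pm[\PP(\nu_Z\oplus\K)] .
\]
The last term is a split $\PP^{r-1}$-bundle over $Z$; the structure group acts on the summand $\K$ through conjugation only. If $\K=\C$ and $E$ is orientable, then both terms on the right are orientable, since off a submanifold of codimension two they are open subsets of $E$. Induction on $r$ finishes the proof.
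\end{proof}

\subsection{Proof of Theorem~\ref{thm-A}}

By Proposition~\ref{prop-ins} and Lemma~\ref{lem-effect}(a), surgery on a framed $k$-sphere with $0\le k\le n-2$ takes good manifolds to good manifolds.

\begin{lemma}\label{lem-handles}
Let $M_1$ be good and let $M$ be closed and connected. Suppose that either $M_1$ and $M$ are oriented cobordant, or they are cobordant and $M$ is non-orientable. Then $M$ is good.
\end{lemma}

\begin{proof}
Take a connected cobordism from $M_1$ to $M$, oriented in the first case. It has a handle decomposition ordered by index, with no handles of index $0$ or $n+1$ \cite[Theorems 4.8 and 8.1]{Mi65}. The level $M_2$ reached after the handles of index at most $n-1$ is good.

Read backwards, the handles of index $n$ show that $M_2$ is obtained from $M$ by surgeries on $0$-spheres. So $M_2$ is the connected sum of $M$ with copies of $S^1\times S^{n-1}$ and of the non-orientable bundle $S^1\tilde\times S^{n-1}$. The latter does not occur in the oriented case. If $M$ is non-orientable, then $M\#(S^1\tilde\times S^{n-1})\cong M\#(S^1\times S^{n-1})$. So in both cases $M$ is obtained from $M_2$ by surgeries on the circles $S^1\times\{\mathrm{pt}\}$. These are allowed because $n\ge3$.
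\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-A}]
Suppose first that $M$ is orientable. Let $M_1$ be good and oriented, and let $E$ be a connected oriented split $\PP^2$-bundle of dimension $n$ with $\K=\C$. By Lemma~\ref{lem-handles}, $M_1\#E\#(-E)$ is good. By Lemma~\ref{lem-effect}(c), it contains an open copy of the manifold $\nu\times\R$ associated with $E$. Proposition~\ref{prop-ins} and Lemma~\ref{lem-effect}(b) now give good manifolds in both classes $[M_1]\pm[E]$. Starting from $M_0$ and using Lemma~\ref{lem-gen}, we reach a good manifold in the class $[M]$. By Lemma~\ref{lem-handles}, $M$ is good.

If $M$ is non-orientable, argue in the same way in unoriented cobordism, with $M_1\#E\#E\#(S^1\tilde\times S^{n-1})$ in place of $M_1\#E\#(-E)$. Finally, the volume can be prescribed, as noted after Definition~\ref{def-mod}.
\end{proof}

\section{Abstract setup}\label{sec-abs}

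Let $\varphi_t$ be a $C^\infty$ flow on a closed Riemannian manifold $M$, preserving a probability measure $\mu$. Let $\omega=(\omega_j)_{j\in\Z}$ be a stationary irreducible aperiodic Markov chain with finitely many states. Denote its path space by $\Sigma$, its law by $\Prob$ and the shift by $\sigma$. We assume the following.

\begin{itemize}
\item[{\bf(H1)}] There are measurable maps $\pi:\Sigma\to M$ and $\tau:\Sigma\to\R$, with $\inf\tau>0$, such that $\varphi_{\tau(\omega)}\pi\omega=\pi\sigma\omega$ almost surely. The map $(\omega,r)\mapsto\varphi_r\pi\omega$ sends the normalised measure $\Prob\times\mathrm{Leb}$ on $\{0\le r<\tau(\omega)\}$ to $\mu$.
\item[{\bf(H2)}] $\Prob(\tau>t)\ll e^{-ct}$.
\item[{\bf(H3)}] There are $\theta\in(0,1)$ and a set of full measure such that, if $\omega,\omega'$ lie in this set and agree on $[-k,k]$ for some $k\ge1$, then
\[
d(\pi\omega,\pi\omega')\ll\theta^k,\qquad\min\{1,|\tau(\omega)-\tau(\omega')|\}\ll e^{C\tau(\omega)}\theta^k .
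\]
\end{itemize}
The roof function $\tau$ may be unbounded, and it depends on both the past and the future. Write $\tau_j$, $j\in\Z$, for its Birkhoff cocycle. Let $\tau^L(\omega)$ be the minimum of $L$ and the essential infimum of $\tau$ on the cylinder of $\omega$ over $[-L,L]$. Then $\inf\tau\le\tau^L\le\tau$ almost surely, for large $L$.

\begin{lemma}\label{lem-couple}
Assume (H1)--(H3). Then $\|\tau-\tau^L\|_2\ll e^{-cL}$. Moreover, let $\omega,\omega'$ be random sequences, each with law $\Prob$.
\begin{itemize}
\item[(a)] If they agree on $[-L,L]$, then $\|D(\omega,\omega')\|_2\ll e^{-cL}$, where
\[
D(\omega,\omega')=|\tau(\omega)-\tau(\omega')|+\sup_{0\le r\le\tau(\omega)}d(\varphi_r\pi\omega,\varphi_r\pi\omega').
\]
\item[(b)] If they agree on $[-L,\infty)$, then $\|\sup_{t\ge0}d(\varphi_t\pi\omega,\varphi_t\pi\omega')\|_2\ll e^{-cL}$. If they agree on $(-\infty,L]$, the same holds with the supremum over $t\le\tau(\omega)$.
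\end{itemize}
\end{lemma}

\begin{proof}
For small $\eps>0$, both $\tau-\tau^L$ and $D$ are exponentially small in $L$ on $\{\tau(\omega)\le\eps L\}$, by (H3) and Gronwall's inequality. By (H2) the complement has exponentially small probability, and $\tau\in L^4$. This gives the first claim and (a).

For (b), write $t=\tau_j(\omega)+r$ with $0\le r\le\tau(\sigma^j\omega)$. Then $\varphi_t\pi\omega=\varphi_r\pi\sigma^j\omega$, and $\varphi_t\pi\omega'$ is within $C|\tau_j(\omega)-\tau_j(\omega')|$ of $\varphi_r\pi\sigma^j\omega'$. So the supremum is $\ll\sum_jD(\sigma^j\omega,\sigma^j\omega')$, summed over $j\ge0$ in the first case and over $j\le0$ in the second. By (a), the $j$th term has norm $\ll e^{-c(L+|j|)}$.
\end{proof}

Fix $R\ge1$. Let $\omega'$ be obtained from $\omega$ by \emph{resampling} $[-R,R]$: the two sequences agree outside this interval and, given those symbols, are independent and identically distributed. For $g\in C^1(M)$ let $\bar g(\omega)=\int_0^{\tau(\omega)}g(\varphi_r\pi\omega)\,dr$ be the induced observable, and set
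\[
\Delta_g=\sum_{j\in\Z}\big(\bar g(\sigma^j\omega)-\bar g(\sigma^j\omega')\big).
\]
By Lemma~\ref{lem-couple}(a), the series converges in $L^2$ and $\|\Delta_g\|_2\ll\|g\|_{C^1}$. The choice $g=1$ gives $\bar g=\tau$. Our last hypothesis is:

\begin{itemize}
\item[{\bf(H4)}] For some $R$, we have $1-\E\cos(b\Delta_1)\gg\min\{b^2,b^{-4}\}$ for all real $b\ne0$.
\end{itemize}

\section{Rapid mixing and limit laws}\label{sec-mix}

\begin{prop}\label{prop-mix}
Assume (H1)--(H4). Then the estimate in Theorem~\ref{thm-B}(b) and the convergence in Theorem~\ref{thm-B}(c) hold.
\end{prop}

We compare the flow with the suspension under $\tau^L$, whose twisted transfer operators satisfy bounds that are polynomial in $L$.

\subsection{Twisted transfer operators}

The words $x_j=(\omega_{j-L},\dots,\omega_{j+L})$ form a finite Markov chain, and $\tau^L$ is a function of $x_0$. On $L^2$ of the law of $x_0$ define
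\[
P_sf(x_0)=\E\big[e^{-s\tau^L(x_1)}f(x_1)\mid x_0\big],\qquad\Pi f=\E f .
\]
For $|\operatorname{Re}s|,|\operatorname{Re}s'|\le1/L$ we have $\|P_s-P_{s'}\|\ll L|s-s'|$.

\begin{lemma}\label{lem-res}
The following hold for large $L$, with constants independent of $L$.
\begin{itemize}
\item[(a)] If $0<|s|\le L^{-6}$, then $\|(1-P_s)^{-1}\|\ll L^2/|s|$.
\item[(b)] If $b$ is real, $L^{-7}\le|b|\le L$ and $|s-ib|\le L^{-17}$, then $\|(1-P_s)^{-1}\|\ll L^{15}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $\|P_0^k-\Pi\|\ll\min\{1,e^{-c(k-2L)}\}$. Hence $Q_s=(1-P_s+\Pi)^{-1}$ exists and has norm $O(L)$, first for $s=0$ and then for $|s|\le cL^{-2}$. Put $\kappa(s)=1-\E(Q_s1)$. Since $\Pi$ has rank one,
\[
(1-P_s)^{-1}=Q_s+\kappa(s)^{-1}Q_s\Pi Q_s\quad\text{whenever }\kappa(s)\ne0 .
\]
From $Q_01=1$ and $\Pi Q_0=\Pi$ we get $\kappa(0)=0$ and $\kappa'(0)=\E\tau^L\ge\inf\tau$. By Cauchy's estimate, $\kappa''=O(L^5)$ for $|s|\le L^{-6}$. So $|\kappa(s)|\gg|s|$ there.

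(b) Let $S=\sum_{j=1}^{10L}\tau^L(x_j)$. Let $h$ be the conditional expectation of $e^{-ibS}$ given all symbols outside $[5L-R,5L+R]$. Then $|h|\le1$, and $|h|$ depends only on the symbols in $[3L-R,7L+R]$. For unit vectors $f_1,f_2$,
\[
|\langle f_1,P_{ib}^{10L}f_2\rangle|\le\tfrac12\,\E\big[(|f_1(x_0)|^2+|f_2(x_{10L})|^2)\,|h|\big].
\]
For large $L$, the joint law of two blocks of symbols at distance at least $L$ dominates half the product of their laws. Applying this to $|f_i|^2$ and $1-|h|$ gives
\[
\|P_{ib}^{10L}\|\le1-\tfrac12\E(1-|h|)\le1-\tfrac14(1-\E|h|^2).
\]
Now $\E|h|^2=\E\cos(b\Delta^L)$, where $\Delta^L$ is defined like $\Delta_1$ with $\tau^L$ in place of $\tau$. Only the terms with $|j|\le L+R$ contribute to $\Delta^L$, so Lemma~\ref{lem-couple} gives $\|\Delta^L-\Delta_1\|_2\ll e^{-cL}$. By (H4), $\|P_{ib}^{10L}\|\le1-cL^{-14}$. As $\|P_{ib}\|\le1$, this gives $\|(1-P_{ib})^{-1}\|\ll L^{15}$. A Neumann series extends the bound to $|s-ib|\le L^{-17}$.
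\end{proof}

\subsection{Proof of Proposition~\ref{prop-mix}}

Let $F,G$ be as in Theorem~\ref{thm-B}(b), and put $\cC(t)=\int F\cdot G\circ\varphi_t\,d\mu$. All constants below are independent of the times $s_i,t_j$. Let $t$ be large and $L=\lfloor t^{1/20}\rfloor$.

{\bf Smoothing:}
Choose a Schwartz function $k$ whose Fourier transform $\hat k$ is supported in $[-1,1]$ and equals $1$ near $0$. Put $k_L(r)=Lk(Lr)$. Every derivative of $\cC$ is bounded, because differentiation along the flow commutes with $\varphi_{t_j}$. So Taylor's formula gives $\cC(t)=\cC*k_L(t)+O(t^{-\infty})$. Write $F_r(\omega)=F(\varphi_r\pi\omega)$, and similarly $G_r$. By (H1),
\begin{equation}\label{eq-sum}
\cC*k_L(t)=\frac1{\E\tau}\sum_{j\in\Z}\E\int_0^\tau\!\!\int_0^{\tau\circ\sigma^j}F_r\,(G_{r'}\circ\sigma^j)\,k_L(t-\tau_j-r'+r)\,dr'\,dr .
\end{equation}
For $j<0$ or $j>t^2$, the argument of $k_L$ has modulus at least $t$. These terms together contribute $O(t^{-\infty})$.

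{\bf Truncation:}
In the remaining terms replace $\tau$ by $\tau^L$ throughout. Then replace $F_r$ by $\E[F_r\mid\omega_i,\ i\le L]$ and $G_r$ by $\E[G_r\mid\omega_i,\ i\ge-L]$. By Lemma~\ref{lem-couple}, applied to $\omega$ and a copy with resampled future or past, the total error is $\ll t^Ce^{-cL}$. By the Markov property we may now, with no error, replace these two functions by
\[
F^L_r=\E[F_r\mid x_0],\qquad G^L_r=\E[G_r\mid x_0].
\]
Let $\cC_L$ be the correlation function of $F^L$ and $G^L$ for the suspension flow under $\tau^L$, and let $A_L$ be the product of their means. Using \eqref{eq-sum} for that flow, we obtain
\[
\cC(t)=\cC_L*k_L(t)+O(t^{-\infty}),\qquad A_L=\int F\,d\mu\int G\,d\mu+O(e^{-cL}).
\]
It remains to show that $\cD*k_L(t)=O(t^{-\infty})$, where $\cD=(\cC_L-A_L)1_{[0,\infty)}$.

{\bf The Laplace transform:}
Summing over the number of returns to the base gives, for $\operatorname{Re}s>0$,
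\[
\hat\cD(s)=\int_0^\infty e^{-sr}\cD(r)\,dr=\frac{Z(s)+\E\big[U_s\cdot(1-P_s)^{-1}P_0V_s\big]}{\E\tau^L}-\frac{A_L}s ,
\]
where
\[
U_s=\int_0^{\tau^L}e^{-s(\tau^L-r)}F^L_r\,dr,\qquad V_s=\int_0^{\tau^L}e^{-sr}G^L_r\,dr,
\]
\[
Z(s)=\E\int_0^{\tau^L}\!\!\int_r^{\tau^L}e^{-s(r'-r)}F^L_rG^L_{r'}\,dr'\,dr .
\]
These three functions are entire in $s$, and they are $O(L^2)$ for $|\operatorname{Re}s|\le1/L$. By Lemma~\ref{lem-res}(a), $\hat\cD$ extends to $|s|\le L^{-6}$ with at most a simple pole at $0$. The suspension flow is ergodic, so $\cD$ tends to zero in the Ces\`aro sense and the residue vanishes.

By the maximum principle and Lemma~\ref{lem-res}(b), $\hat\cD$ is therefore holomorphic and $O(L^{19})$ on the $L^{-17}$-neighbourhood of $i[-L,L]$. Cauchy's estimates and $m$ integrations by parts give
\[
\cD*k_L(t)=\frac1{2\pi}\int\hat\cD(ib)\,\hat k(b/L)\,e^{ibt}\,db=O\big(L^{20}(L^{17}/t)^m\big)
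\]
for every $m$. This proves the estimate in Theorem~\ref{thm-B}(b).

{\bf The Central Limit Theorem:}
We use the method of cumulants, as in \cite{BG20}. Let $j_1\le\dots\le j_m$ be integers whose largest consecutive gap is $\ell\ge1$. By the estimate just proved, each mixed moment of the functions $v\circ\varphi_{j_i}$ factorises across this gap, up to $O(\ell^{-\infty})$. The joint cumulant of two independent groups of variables vanishes, so the joint cumulant of the $v\circ\varphi_{j_i}$ is $O(\ell^{-\infty})$.

There are $O(k\ell^{m-1})$ such tuples in $[0,k)$. Hence the $m$th cumulant of $\sum_{j<k}v\circ\varphi_j$ is $O(k)$. After division of the sum by $\sqrt k$, the cumulants of order $m\ge3$ tend to zero, and the variance tends to $\sigma^2(v)=\sum_{j\in\Z}\int v\cdot v\circ\varphi_j\,d\mu$. The convergence in Theorem~\ref{thm-B}(c) follows. \qed

\appendix
\section{Checking (H1)--(H4) for the modified Anosov flow}\label{sec-ver}

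Let $A\in SL(n-1,\Z)$ be hyperbolic. Let $M_0=(\T^{n-1}\times\R)/\big((x,s+1)\sim(Ax,s)\big)$, with $X_0=\partial_s$ and $\mu_0=dx\,ds$. By Theorem~\ref{thm-A} there is a saddle modification $X$ of $X_0$ on $(M,\mu)$.

A Markov partition $\{R_a\}$ for $A$, of arbitrarily small diameter, gives a coding $x:\Sigma\to\T^{n-1}$ by a mixing subshift of finite type. The coding is H\"older, finite-to-one and almost everywhere injective, and it sends the Parry measure $\Prob$, which is Markov, to Lebesgue measure \cite{Bo70,Bo75}.

\subsection{Verifying (H1)--(H3)}

By (M2) and compactness, if the partition is fine enough then there are heights $h_a\in(0,\frac1{10})$ with $R_a\times\{h_a\}\subset\Omega$. For $\omega$ whose orbit lies in $\Omega$, set
\[
\pi\omega=\Phi(x(\omega),h_{\omega_0}),\qquad\tau(\omega)=\int_{h_{\omega_0}}^{1+h_{\omega_1}}\rho(x(\omega),s)\,ds .
\]
Then (H1) follows from (M1) and (M2). For every $s\in[0,1]$ we have $\tau(\omega)\le\sum_{j=-1}^1T(x(\omega),s+j)$, so (H2) follows from (M5). The first bound in (H3) holds because $\Phi$ is Lipschitz on the compact set $Q=\bigcup_aR_a\times\{h_a\}$.

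For the second bound, take a smooth $\chi\ge0$ with compact support in $\Omega$ and $\chi=1$ near $Q$. Then $\tilde\chi=(\chi/\rho)\circ\Phi^{-1}$ extends by zero to a smooth function on $M$. The function $c_\omega(t)=\int_0^t\tilde\chi(\varphi_r\pi\omega)\,dr$ is non-decreasing. It satisfies $c_\omega'(t)\ge c$ for $|t-\tau(\omega)|\le c$, and
\[
c_\omega(\tau(\omega))=\int_{h_{\omega_0}}^{1+h_{\omega_1}}\chi(x(\omega),s)\,ds .
\]
Let $\omega,\omega'$ agree on $[-k,k]$ and put $\eta=Ce^{C\tau(\omega)}\theta^k$. The last formula gives $|c_\omega(\tau(\omega))-c_{\omega'}(\tau(\omega'))|\le\eta$. Gronwall's inequality gives $|c_\omega-c_{\omega'}|\le\eta$ on $[0,\tau(\omega)+1]$. If $3\eta\le c^2$, it follows that
\[
c_{\omega'}(\tau(\omega)-3\eta/c)<c_{\omega'}(\tau(\omega'))<c_{\omega'}(\tau(\omega)+3\eta/c).
\]
So $|\tau(\omega)-\tau(\omega')|\le3\eta/c$. If $3\eta>c^2$ there is nothing to prove. Thus (H1)--(H3) hold for every saddle modification of $X_0$.

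\subsection{Arranging (H4) by an analytic time change}

By (M2) there is a smooth function $\chi_0$, with compact support in $\Omega\cap\{\frac12<s<\frac35\}$, such that $\int_0^1\chi_0(x,s)\,ds=1$ for all $x$. Given $w\in C^\infty(\T^{n-1})$, the function
\begin{equation}\label{eq-lift}
g=(\chi_0w/\rho)\circ\Phi^{-1}
\end{equation}
is smooth on $M$, and $\bar g(\omega)=w(x(\omega))$.

\begin{lemma}\label{lem-rank}
For some $R$ there are positive analytic functions $g_1,g_2$ on $M$ such that $\Delta_{g_1}$ and $\Delta_{g_2}$ are linearly independent in $L^2$.
\end{lemma}

\begin{proof}
Let $\omega^0$ be periodic. The sequences that differ from $\omega^0$ in finitely many places lie on infinitely many shift orbits. Since the coding is finite-to-one, we can choose two of them, $\omega^1$ and $\omega^2$, such that $x(\omega^0),x(\omega^1),x(\omega^2)$ lie on distinct $A$-orbits. Choose $R$ so that the three sequences agree outside $[-R,R]$.

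For $i=1,2$, the homoclinic point $x(\omega^i)$ is isolated in the union of the three orbits. Let $w_i$ be smooth, equal to $1$ at this point and to $0$ on the rest of the union. For the corresponding function \eqref{eq-lift}, $\Delta_g$ is a continuous function on the set of pairs that agree outside $[-R,R]$, and this set is the support of the law of $(\omega,\omega')$. Its value at $(\omega^j,\omega^0)$ is $\delta_{ij}$. So the bounded linear map $g\mapsto\Delta_g$ from $C^1(M)$ to $L^2$ has rank at least two. The lemma follows because the positive analytic functions span a dense subspace of $C^1(M)$.
\end{proof}

Consider $g=g_1+ag_2$ with $a>0$, and two independent samples of $(\omega,\omega')$. Let $\Delta^{(1)},\Delta^{(2)}$ be the corresponding values of $\Delta_g$. By Lemma~\ref{lem-rank}, with positive probability the ratio $\alpha=\Delta^{(1)}/\Delta^{(2)}$ is a non-constant M\"obius function of $a$. Almost every real number $\alpha$ satisfies
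\begin{equation}\label{eq-dio}
|k_2\alpha-k_1|\ge c(\alpha)\,k_2^{-2}\qquad\text{for all }k_1,k_2\in\Z,\ k_2\ne0,
\end{equation}
for some $c(\alpha)>0$. By Fubini's theorem we can fix $a$ such that, with positive probability, $\Delta^{(2)}\ne0$ and \eqref{eq-dio} holds.

On this event write $b\Delta^{(i)}=2\pi(k_i+\eps_i)$, with $k_i\in\Z$ and $|\eps_i|\le\frac12$. If $k_2=0$, then $|\eps_2|\gg|b|$. Otherwise $|k_2|\ll|b|$ and $|\eps_1-\alpha\eps_2|=|k_2\alpha-k_1|\gg b^{-2}$. In both cases
\[
2-\cos(b\Delta^{(1)})-\cos(b\Delta^{(2)})\gg\min\{b^2,b^{-4}\},
\]
with a positive constant that depends on the samples but not on $b$. Taking expectations gives the bound in (H4) for $\Delta_g$. The bound survives multiplication of $g$ by a constant, so we may assume that $\int g\,d\mu=1$.

The field $X/g$ preserves $g\mu$ and is again a saddle modification. Its roof function is $\bar g$, so it satisfies (H1)--(H4). Finally, Moser's argument \cite{Ms65} gives an analytic diffeomorphism of $M$ carrying $g\mu$ to $\mu$. Indeed, choose an analytic metric with volume $\mu$ and solve $\operatorname{div}\nabla u=g-1$. The solution is analytic by elliptic regularity. The flow of the time-dependent field $\nabla u/((1-t)g+t)$ from $t=0$ to $t=1$ is the required map. Conjugating by it gives the flow of Theorem~\ref{thm-B}.

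\subsection{Lyapunov exponents and the variance}

In the coordinates $x$, the Poincar\'e map from $\pi\omega$ to $\pi\sigma^j\omega$ is $A^j$. On $Q$ the derivative of $\Phi$ and its inverse are bounded, and $\tau_j/j\to\E\tau$ almost surely. So the exponents of the flow on $TM/\R X$ are the numbers $\log|\lambda|/\E\tau$, where $\lambda$ runs over the eigenvalues of $A$. They are non-zero.

Let $v$ be the function \eqref{eq-lift} for $w(x)=\cos2\pi x_1$. It has zero mean. Suppose that $\sigma^2(v)=0$. Since correlations decay rapidly, the sums $\sum_{j<k}v\circ\varphi_j$ are then bounded in $L^2$, and hence so are the integrals $\int_0^tv\circ\varphi_r\,dr$. Therefore these integrals equal $u\circ\varphi_t-u$ for some $u\in L^2$. Take a version of $u$ that is continuous along almost every orbit, and restrict it to the section. This shows that $w$ is a measurable coboundary for $A$. By Liv\v sic's regularity theorem \cite{Li72} it is a continuous coboundary. This is impossible, because $w=1$ at the fixed point $0$. Hence $\sigma^2(v)>0$.

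\end{document}
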